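\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cm}{\mathbb{C}}
\newcommand{\Sw}{\mathcal{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\sloppy
\title{Fourier uniqueness below the time-frequency density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Fourier uniqueness pair in $\R^d$ whose two sets have $O(|x|^a)$ and $O(|\xi|^b)$ points in the unit balls centered at $x$ and $\xi$ exists if and only if $ab\ge 1$, in every dimension, whereas an interpolation formula requires $ab\ge d^2$. In particular, there are uniqueness sets with $O(R^{d+1})$ instead of $R^{2d}$ points in the ball of radius $R$. On the real line we construct uniqueness pairs which fall short of Kulikov's $4WT$ bound by a constant factor at every radius, and we show that no more than a constant factor can be saved.
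\end{abstract}
\maketitle

\section{Introduction}

Radchenko and Viazovska \cite{RV} discovered that an even Schwartz function can be rebuilt from the samples of $f$ and $\hat f$ at the square roots of the integers. Kulikov \cite{Ku} then showed that formulas of this kind cannot be more economical. If the coefficients of an interpolation formula with nodes $\Lambda$ for $f$ and $M$ for $\hat f$ are polynomially bounded, then
\begin{equation}\label{4WT}
n_\Lambda(R_1)+n_M(R_2)\ge 4R_1R_2-C\log^{2+\eps}(4R_1R_2),
\end{equation}
in agreement with the $4WT$ Theorem of Slepian \cite{Sl}. Here and below all sets of nodes are locally finite, $n_\Lambda(x,R)$ is the number of points of $\Lambda$ within distance $R$ of $x$, and $n_\Lambda(R)=n_\Lambda(0,R)$. In $\R^d$ his argument gives
\begin{equation}\label{4WTd}
n_\Lambda(R_1)+n_M(R_2)\ge c(R_1R_2)^d
\end{equation}
for large $R_1,R_2$, see Section \ref{remarks}.

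We call $(\Lambda,M)$ a \emph{uniqueness pair} if the only $f$ in the Schwartz space $\Sw(\R^d)$ with $f|_\Lambda=0$ and $\hat f|_M=0$ is $f=0$. How many nodes does this weaker property require? Kulikov stressed that his theorem needs more than uniqueness and illustrated this by a result of Ascensi, Lyubarskii and Seip \cite{ALS}, in which Gaussians replace the point evaluations. For point evaluations themselves, later work has pointed in the opposite direction. Improving on \cite{RS}, Kulikov, Nazarov and Sodin \cite{KNS} proved that on the line uniqueness sets in exactly at the density \eqref{4WT}, provided that density is measured by the gaps between consecutive nodes. Adve \cite{Ad} obtained a version in $\R^d$, for sufficiently fine nets and for sufficiently separated sets, with the transition at the order of magnitude \eqref{4WTd}. Lysen \cite{Ly} found pairs of critical density on the line and suggested that the densities needed for uniqueness and for interpolation are comparable.

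We show that in dimensions $d\ge2$ they are not even of the same order. The threshold for uniqueness does not depend on the dimension.

\begin{theorem}\label{main}
Let $d\ge1$ and $a,b>0$. A uniqueness pair $(\Lambda,M)$ in $\R^d$ with
\begin{equation}\label{local}
n_\Lambda(x,1)=O(|x|^a),\qquad n_M(\xi,1)=O(|\xi|^b),\qquad |x|,|\xi|\to\infty,
\end{equation}
exists if and only if $ab\ge1$. If $ab=1$, then neither $O$ can be replaced by $o$.
\end{theorem}

For comparison, \eqref{4WTd} and \eqref{local} force $ab\ge d^2$. Taking $a=b=1$ we obtain a set $\Lambda\cup M$ with $O(R^{d+1})$ points in the ball of radius $R$ on which a nonzero Schwartz function and its Fourier transform cannot both vanish. To our knowledge the sparsest such sets known before are those of \cite{Ad}, with about $R^{2d}$ points.

The negative part of Theorem \ref{main} assumes no separation of the nodes, but it does limit their number in each unit ball. The next theorem uses only the counting functions.

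\begin{theorem}\label{flat}
\begin{enumerate}[(i)]
\item Let $\Lambda,M\subset\R^d$ be nonempty and let $n_\Lambda(R)\,n_M(R^A)=o(R^{d+Ad})$ for some $A>0$. Then for all $g_1,g_2\in\Sw$ there is $f\in\Sw$ such that $f-g_1$ vanishes to infinite order on $\Lambda$ and $\hat f-\hat g_2$ vanishes to infinite order on $M$. Moreover, $(\Lambda,M)$ is not a uniqueness pair.
\item If $\omega(R)\to\infty$, then there are $\Lambda,M\subset\R^d$ with $n_\Lambda(R)+n_M(R)=O(R^d\omega(R))$ such that $f=0$ whenever $f\in\Sw$ and $\hat f$ vanish to infinite order on $\Lambda$ and $M$ respectively.
\end{enumerate}
\end{theorem}

Thus for completely arbitrary uniqueness pairs the least growth exponent of $n_\Lambda+n_M$ lies between $d$ and $d+1$. We do not determine it in this generality when $d\ge2$. However, we do get an exact answer when one of the sets is separated and the other is arbitrary. We say that $\Lambda$ is \emph{$\alpha$-separated} if $|\lambda-\lambda'|\ge c(1+|\lambda|)^{-\alpha}$ for some $c>0$ and all distinct $\lambda,\lambda'\in\Lambda$. Such a set has $n_\Lambda(R)=O(R^{d(1+\alpha)})$.

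\begin{theorem}\label{half}
Let $\alpha,q>0$. A uniqueness pair $(\Lambda,M)$ in $\R^d$ in which $\Lambda$ is $\alpha$-separated and $n_M(R)=O(R^q)$ exists if and only if $q\ge\max(d,1+1/\alpha)$.
\end{theorem}

Here \eqref{4WTd} would force $q\ge d(1+1/\alpha)$, so the product of the two exponents is replaced by their maximum. For $\alpha=1/d$ we meet the exponent $d+1$ again. For $d\ge 2$ and $\alpha=1/(d-1)$ the set $M$ has finite density.

On the line the exponents for uniqueness and for interpolation agree, but the constants do not.

\begin{theorem}\label{line}
Let $d=1$, $p,q>1$ and $1/p+1/q=1$. For some $\theta<1$ there is a uniqueness pair with
\begin{equation}\label{theta}
n_\Lambda(R)\le\frac{4\theta}{p}R^p,\qquad n_M(R)\le\frac{4\theta}{q}R^q
\end{equation}
for all $R>0$. If $\theta>0$ is small enough, then no uniqueness pair satisfies \eqref{theta} for all large $R$.
\end{theorem}

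For $p=q=2$ this gives $n_\Lambda(R)+n_M(R)\le4\theta R^2$, so \eqref{4WT} fails for every large $R_1=R_2$.

Our uniqueness pairs are unions of periodic blocks with growing holes around the origin. Such unions were used by Kolountzakis \cite{Ko} to build crystalline measures, and periodization over a dense family of shifts appears in the uniqueness theorems of Benedicks \cite{Be} and of Olevskii and Ulanovskii \cite{OU}. The saving comes from the fact that a block needs to be dense in only one direction. For the negative results we correct a function alternately on $\Lambda$ and on $M$, following \cite{KNS}. To allow clusters of nodes, we produce the corrections by the singular weight method of H\"ormander and Bombieri \cite{Ho,Bo}. In Theorem \ref{flat} we use instead the Hilbert--Schmidt bound familiar from \cite{AB}, applied to a dyadic decomposition similar to that of \cite{SVW}.

We write $e(t)=e^{2\pi it}$, $\F f(\xi)=\hat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$ and $\br z=(1+|z|^2)^{1/2}$. We fix a smooth $\phi:\R^d\to[0,1]$ with $\phi(x)=1$ for $|x|\le1$ and $\phi(x)=0$ for $|x|\ge2$. Note that $(t\Lambda,t^{-1}M)$ is a uniqueness pair if and only if $(\Lambda,M)$ is.

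\section{Periodic blocks}

Let $T,W\in\N$, $h>0$ and $v,\eta\in\R^{d-1}$. Let $J$ consist of $2TW+1$ equally spaced points of $[W/4,W/2]$, endpoints included. The \emph{block} with these parameters is the pair
\begin{align*}
\Lambda_*&=\{t\in W^{-1}\Z:|t|>T\}\times(v+h\Z^{d-1}),\\
M_*&=(J+W\Z)\times(\eta+h^{-1}\Z^{d-1}),
\end{align*}
where the second factors are absent if $d=1$. We have $|\lambda|>T$ on $\Lambda_*$ and $|\mu|\ge W/4$ on $M_*$. For $f\in\Sw(\R^d)$ we put
\begin{equation}\label{uF}
u(t)=h^{d-1}\sum_{x'\in v+h\Z^{d-1}}f(t,x')e(-\eta\cdot x'),\qquad F(\tau)=\sum_{k\in\Z}\hat u(\tau+kW).
\end{equation}

\begin{lemma}\label{block}
There is a constant $C_*$, depending only on the block, such that
\[
\sup_{\tau\in\R}|F(\tau)|\le C_*\Big(\sum_{\lambda\in\Lambda_*}|f(\lambda)|+\sum_{\mu\in M_*}|\hat f(\mu)|\Big).
\]
\end{lemma}

\begin{proof}
We have $u\in\Sw(\R)$, and the Poisson summation formula gives
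\begin{equation}\label{poisson}
\hat u(\tau)=\sum_{m\in h^{-1}\Z^{d-1}}\hat f(\tau,\eta+m)e(m\cdot v),\qquad F(\tau)=\frac1W\sum_{t\in W^{-1}\Z}u(t)e(-t\tau).
\end{equation}
By the first identity, $|F|\le\sum_{M_*}|\hat f(\mu)|$ on $J$. In the second one the terms with $|t|>T$ contribute at most $C\sum_{\Lambda_*}|f(\lambda)|$. The remaining terms form a $W$-periodic trigonometric polynomial of degree at most $TW$. Since $J$ has $2TW+1$ points which are distinct modulo $W$, such a polynomial is bounded by a constant times its maximum on $J$.
\end{proof}

\section{Sparse sets and singular weights}

Let $r>1$ and $\eps>0$. We call $E\subset\R^d$ \emph{$(r,\eps)$-sparse} if at least one of the following conditions holds:
\begin{enumerate}[(a)]
\item $n_E(R)\le\eps R^r$ for all large $R$;
\item there are $\kappa>0$ and $\sigma<1$ such that $n_E(x,\kappa|x|^\sigma)\le\eps\kappa|x|^{\sigma+r-1}$ for all large $|x|$.
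\end{enumerate}
In (b) the number of points in a ball is compared with its radius and not with its volume. The goal of this section is the following result.

\begin{theorem}\label{sparse}
Let $1/r+1/r'=1$. There is $\eps=\eps(d,r)>0$ such that if $\Lambda$ is $(r,\eps)$-sparse and $M$ is $(r',\eps)$-sparse, then the space of $f\in\Sw(\R^d)$ with $f|_\Lambda=0$ and $\hat f|_M=0$ is infinite-dimensional.
\end{theorem}

We write $z=x+iy\in\Cm^d$ and denote by $Lu$ the least eigenvalue of the complex Hessian of $u$. In terms of real directional derivatives,
\[
Lu=\min_{|\nu|=1}\tfrac14\big(\partial_\nu^2u+\partial_{i\nu}^2u\big).
\]
We will use the following form of H\"ormander's theorem \cite[Theorem 4.4.2]{Ho}.

\begin{theorem}[H\"ormander]\label{dbar}
Let $\psi$ be plurisubharmonic on $\Cm^d$ and let $\Theta$ be a $\bar\partial$-closed $(0,1)$-form with $\int|\Theta|^2e^{-\psi}<\infty$. Then there is $v$ with $\bar\partial v=\Theta$ and
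\[
\int_{\Cm^d}|v|^2e^{-\psi}\br z^{-4}\le\int_{\Cm^d}|\Theta|^2e^{-\psi}.
\]
\end{theorem}

Our weights will have two parts. The first one is responsible for the decay on $\R^d$:
\[
\Phi(z)=(1+|x|^2+K|y|^2)^{r/2}-2\br z^r .
\]
The real Hessian of $\br z^r$ lies between $c_r\br z^{r-2}$ and $C_r\br z^{r-2}$, with $c_r>0$. Hence for $K\ge1$ the first term of $\Phi$ has complex Hessian at least
\[
\tfrac14c_rK(1+|x|^2+K|y|^2)^{r/2-1}\ge\tfrac14c_rK^{1/2}\br z^{r-2}.
\]
We can therefore fix $K$, and then $H\ge1$, both depending only on $r$, so that
\begin{equation}\label{Phi}
L\Phi\ge\br z^{r-2},\qquad -2\br z^r\le\Phi(z)\le-\tfrac12|x|^r+(H-1)|y|^r.
\end{equation}
The second part is responsible for the nodes.

\begin{lemma}\label{weight}
Let $0<\gamma<1$. There is $C_0=C_0(d,r,\gamma)$ such that for every $(r,\eps)$-sparse set $E$ one can find a constant $C$ and a real smooth function $u$ on $\Cm^d\setminus E$ with the following properties:
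\begin{enumerate}[(i)]
\item $u(z)-2d\log|z-\lambda|$ is bounded near each $\lambda\in E$;
\item $Lu\ge-C_0\eps\br z^{r-2}$ and $u\le C_0\eps|z|^r+C$;
\item $u\ge-C$ when $|y|\ge\gamma\br x/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth function $\ell\le0$ on $\Cm^d\setminus\{0\}$ which equals $2d\log|z|$ for $|z|\le1/2$ and vanishes for $|z|\ge1$. Then $L\ell\ge-C_d$. With radii $\rho_\lambda$ to be specified, put
\[
u_0(z)=\sum_{\lambda\in E}\ell\Big(\frac{z-\lambda}{\rho_\lambda}\Big).
\]
The sum will be locally finite, so $Lu_0$ is bounded below on bounded sets. It is therefore enough to verify the bound for $Lu$ at large $|z|$. Indeed, we can then add to $u$ a large multiple of the strictly plurisubharmonic function $\log\br z$.

In case (a) we take $\rho_\lambda=\gamma\br\lambda/10$ and $u=u_0$. This function is nonpositive and vanishes for $|y|\ge\gamma\br x/4$. At a large point $z$ at most $n_E(2|z|)\le\eps(2|z|)^r$ terms contribute to the Hessian, and each of them contributes at least $-C\gamma^{-2}|z|^{-2}$. This proves (ii).

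In case (b) put $\rho(z)=\kappa\br z^\sigma$, $\rho_\lambda=\rho(\lambda)/2$ and $N(z)=\br z^{r-1}$. Let $\Omega$ be the union of the balls $|z-\lambda|\le\rho_\lambda$. Since $\sigma<1$, only finitely many of them meet the set $|y|\ge\gamma\br x/4$. If a large point $z$ belongs to the ball around $\lambda$, then $\rho(\lambda)\sim\rho(z)\sim\kappa|x|^\sigma$, whence $|y|\le\rho(z)$ and $|x-\lambda|\le\kappa|x|^\sigma$. By (b) there are at most $2\eps N\rho$ such $\lambda$. Thus
\begin{equation}\label{Lu0}
Lu_0\ge-C_1\eps\frac N\rho\mathbf 1_\Omega
\end{equation}
for large $|z|$, where $C_1$ depends only on $d$.

To compensate for this, consider $w=|V|$, where $V=(N\rho,Ny)\in\R^{d+1}$. If $P$ is the orthogonal projection onto $V^\perp$, then for a unit vector $\nu$
\[
\partial_\nu^2w\ge|V|^{-1}|P\partial_\nu V|^2-|\partial^2_\nu V|.
\]
For large $|z|$ we have $|\partial_\nu^2V|\le C_2\br z^{r-2}$ with $C_2=C_2(r)$, because the second derivatives of $N\rho$ are $o(\br z^{r-2})$. If in addition $|y|\le\rho$, then $|V|\le\sqrt2N\rho$ and $\partial_\nu V=N\big((0,\im\nu)+o(1)\big)$ as $|z|\to\infty$. In this case the angle between $V$ and $\{0\}\times\R^d$ is at least $\pi/4$, so that
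\[
|P\partial_\nu V|^2+|P\partial_{i\nu}V|^2\ge\big(\tfrac12-o(1)\big)N^2.
\]
Consequently, for large $|z|$,
\[
Lw\ge\frac{N}{20\rho}\mathbf 1_\Omega-C_2\br z^{r-2}.
\]
Also $0\le w\le2|z|^r$ for large $|z|$. In view of \eqref{Lu0} we can take $u=u_0+20C_1\eps w$.
\end{proof}

Given $0<\gamma<1$ and $0<\delta\le1/2$, put $\Sigma=\{z:|y|<\gamma\br x\}$. Let $X_r$ be the Banach space of holomorphic functions in $\Sigma$, and $Y_r$ the Banach space of entire functions, defined by the norms
\[
\|h\|_{X_r}=\sup_\Sigma|h(z)|e^{|z|^r},\qquad\|G\|_{Y_r}=\sup_{\Cm^d}|G(z)|\exp\Big(\delta\big(\tfrac1{10}|x|^r-H|y|^r\big)\Big).
\]
By the Cauchy estimates, elements of $Y_r$ are Schwartz functions on $\R^d$.

\begin{lemma}\label{interp}
There is $\eps=\eps(d,r,\gamma,\delta)>0$ with the following property. If $E$ is the union of two disjoint $(r,\eps)$-sparse sets, then there is a bounded linear operator $\Pi_E:X_r\to Y_r$ with $\Pi_Eh=h$ on $E$. Also, for every $\lambda\in E$ there is $g_\lambda\in Y_r$ which equals $1$ at $\lambda$ and $0$ on $E\setminus\{\lambda\}$.
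\end{lemma}

\begin{proof}
Let $u$ be the sum of the two functions given by Lemma \ref{weight}, and let $\psi=\delta\Phi+u$. For small $\eps$ we have $L\psi\ge0$ off $E$. Since $\psi$ tends to $-\infty$ at the points of $E$, it is plurisubharmonic on $\Cm^d$. Decreasing $\eps$ if necessary, we get from \eqref{Phi}
\[
\psi\le\psi^*+C,\qquad\psi^*(z)=\delta\big(-\tfrac14|x|^r+H|y|^r\big),
\]
while $\psi\ge-\br z^r-C$ for $|y|\ge\gamma\br x/4$.

The function $\chi(z)=\phi\big(4y/(\gamma\br x)\big)$ is supported in $\Sigma$, has a bounded gradient and equals $1$ for $|y|\le\gamma\br x/4$. Therefore
\[
\int|h\bar\partial\chi|^2e^{-\psi}+\int|\chi h|^2e^{-\psi^*}\le C\|h\|_{X_r}^2.
\]
Among the solutions of $\bar\partial v=h\bar\partial\chi$ take the one that minimizes the integral in Theorem \ref{dbar}. It depends linearly on $h$. Put $\Pi_Eh=\chi h-v$. This function is entire, and
\[
\int|\Pi_Eh|^2e^{-\psi^*}\br z^{-4}\le C\|h\|^2_{X_r}.
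\]
The mean value inequality on unit balls now gives $\|\Pi_Eh\|_{Y_r}\le C\|h\|_{X_r}$. Near a point $\lambda\in E$ the function $v$ is holomorphic and $|v(z)|^2|z-\lambda|^{-2d}$ is integrable, so $v(\lambda)=0$.

To obtain $g_\lambda$, repeat the argument with $\chi h$ replaced by a smooth compactly supported function which equals $1$ near $\lambda$ and $0$ near the other points of $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
Let $G\in Y_r$ have norm $1$. Then $\hat G$ is entire, and shifting the integration to $\R^d+iy$ we get
\begin{align*}
|\hat G(\xi+i\tau)|&\le\inf_ye^{\delta H|y|^r+2\pi y\cdot\xi}\int_{\R^d}e^{-\delta|x|^r/10+2\pi x\cdot\tau}dx\\
&\le C_\delta\exp\Big(\delta^{1-r'}\big(-c_1|\xi|^{r'}+c_2|\tau|^{r'}\big)\Big),
\end{align*}
where $c_1,c_2>0$ depend only on $r$. If we choose first $\gamma$ and then $\delta$ small enough, it follows that $|\hat G(\zeta)|\le Ce^{-2|\zeta|^{r'}}$ in $\Sigma$. Together with Montel's theorem this shows that $\F:Y_r\to X_{r'}$ is compact. We choose $\gamma$ and $\delta$ so that $\F^{-1}:Y_{r'}\to X_r$ is compact as well, and take $\eps$ which suits Lemma \ref{interp} for both $r$ and $r'$.

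Let $M'$ be an infinite $(r',\eps)$-sparse set disjoint from $M$. The operator
\[
\K=\Pi_{M\cup M'}\,\F\,\Pi_\Lambda\,\F^{-1}
\]
is compact on $Y_{r'}$. Hence the equation $G-\K G=g$ is solvable for all $g$ in a subspace of finite codimension of the span of $g_\mu$, $\mu\in M'$. For such $g$ put
\[
f=\F^{-1}G-\Pi_\Lambda\F^{-1}G.
\]
Then $f\in\Sw$ and $f=0$ on $\Lambda$, while $\hat f=G-\K G=g$ on $M\cup M'$. So $\hat f=0$ on $M$, and the restrictions $\hat f|_{M'}$ span an infinite-dimensional space.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $ab\ge1$. We may assume that $b=1/a$. Take a sequence $(v_j,\eta_j)$ in which every element of $\Q^{d-1}\times\Q^{d-1}$ occurs infinitely often. Let $(\Lambda_j,M_j)$ be the block with the parameters
\[
T_j=2^j,\qquad W_j=\lceil2^{aj}\rceil,\qquad h=1,\qquad v_j,\qquad\eta_j,
\]
and put $\Lambda=\bigcup\Lambda_j$, $M=\bigcup M_j$. We have $n_{\Lambda_j}(x,1)\le CW_j$, and this number is zero unless $T_j\le|x|+1$. Since the points of $J$ are $1/(8T_j)$ apart, we have $n_{M_j}(\xi,1)\le CT_j$, and this number is zero unless $W_j\le4(|\xi|+1)$. Summing the geometric progressions we get \eqref{local}.

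Suppose that $f|_\Lambda=0$ and $\hat f|_M=0$. Fix rational $v,\eta$ and let $u$ be given by \eqref{uF} with $h=1$. By Lemma \ref{block}, for infinitely many $j$,
\[
\sum_{k\in\Z}\hat u(\tau+kW_j)=0,\qquad\tau\in\R.
\]
Letting $j\to\infty$ we see that $u=0$. Thus
\[
\sum_{n\in\Z^{d-1}}f(t,v+n)e(-\eta\cdot n)=0
\]
for all $t$ and all rational $v,\eta$, and by continuity for all $v,\eta$. Integration in $\eta$ over the unit cube gives $f(t,v)=0$.

Conversely, assume \eqref{local} with $ab<1$. Since $(r-1)(r'-1)=1$ for conjugate exponents, we can choose them so that $r-1>a$ and $r'-1>b$. Then $\Lambda$ and $M$ satisfy (b), for $r$ and $r'$ respectively, with $\kappa=1$, $\sigma=0$ and any $\eps$. By Theorem \ref{sparse} they do not form a uniqueness pair.

Finally, let $ab=1$ and, say, $n_\Lambda(x,1)=o(|x|^a)$. Take $r=1+a$ and $r'=1+b$. For large $|\xi|$ we have $n_{tM}(\xi,t)\le(Ct^{-1-b})\,t|\xi|^b$, so $tM$ is $(r',\eps)$-sparse if $t$ is large. The set $t^{-1}\Lambda$ is $(r,\eps)$-sparse for every $t$, and Theorem \ref{sparse} applies again. \qed

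\section{Proof of Theorem \ref{flat}}

We begin with part (i). Let $R_0$ be a large number and put $T_j=2^jR_0$, $W_j=T_j^A$. Define $\tau_{-1}(f)=2\|f\|_2$ and
\[
\tau_j(f)=\|f\|_{L^2(|x|>T_j)}+\|\hat f\|_{L^2(|\xi|>W_j)},\qquad j\ge0.
\]
For $s\ge1$ let $\B_s$ be the Banach space with the norm $\|f\|_{(s)}=\sup_{j\ge-1}2^{js}\tau_j(f)$. The intersection of these spaces is $\Sw$. The constants below may depend on $d$, $A$, $s$ and the order of a derivative, but not on $R_0$ or $j$.

Let $P_j$ be the Fourier multiplier with the symbol $\phi(\xi/W_j)$. Put $S_jf=\phi(x/T_j)P_jf$, $S_{-1}=0$ and $\Delta_j=S_j-S_{j-1}$. Since $\|f-S_jf\|_2\le\tau_j(f)$, we have $f=\sum_{j\ge0}\Delta_jf$. The function $\Delta_jf$ is supported in the ball $|x|\le2T_j$, and we claim that
\begin{equation}\label{bern}
\|\partial^\beta\Delta_jf\|_2\le CW_j^{|\beta|}2^{-js}\|f\|_{(s)}.
\end{equation}
This is clear for $j\le1$. For $j\ge2$ write
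\[
\Delta_jf=\phi(x/T_j)(P_j-P_{j-1})f+\big(\phi(x/T_j)-\phi(x/T_{j-1})\big)P_{j-1}f.
\]
We have $\|\partial^\beta(P_j-P_{j-1})f\|_2\le CW_j^{|\beta|}\tau_{j-1}(f)$. Splitting $f$ at $|x|=T_{j-2}$ and using the rapid decay of the kernel of $P_{j-1}$, we also have
\[
\|\partial^\beta P_{j-1}f\|_{L^2(|x|>T_{j-1})}\le CW_j^{|\beta|}\big(\tau_{j-2}(f)+(T_jW_j)^{-s}\|f\|_2\big).
\]
Now \eqref{bern} follows from the Leibniz rule.

Let $E_j$ be the $3/W_j$-neighborhood of $\{\lambda\in\Lambda:|\lambda|\le2T_j\}$. Mollifying an indicator function, we find $\chi_j$ supported in $E_j$, equal to $1$ near these points, and with $|\partial^\beta\chi_j|\le CW_j^{|\beta|}$. Put
\[
\Pi_\Lambda f=\sum_{j\ge0}\chi_j\Delta_jf.
\]
The functions $\chi_j\Delta_jf$ also satisfy \eqref{bern}. Using this with $\beta=0$ for $l\le j$, and with $A|\beta|\ge s+1$ for $l>j$, we get
\begin{equation}\label{piece}
2^{ls}\tau_l(\chi_j\Delta_jf)\le C2^{-|l-j|}\|f\|_{(s)},\qquad l\ge-1.
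\end{equation}
So $\Pi_\Lambda$ is bounded on every $\B_s$. If $f\in\Sw$, then the series $f-\Pi_\Lambda f=\sum(1-\chi_j)\Delta_jf$ converges in all Sobolev norms and each of its terms vanishes near $\Lambda$. Hence $f-\Pi_\Lambda f$ vanishes to infinite order on $\Lambda$.

The same construction on the Fourier side, with $T_j$ and $W_j$ interchanged, gives an operator $\Pi_Mf=\sum_{k\ge0}v_k$ such that $\F(f-\Pi_Mf)$ vanishes to infinite order on $M$ for $f\in\Sw$. The terms $v_k$ satisfy the analogue of \eqref{piece}, and $\hat v_k$ is supported in the $3/T_k$-neighborhood $F_k$ of $\{\mu\in M:|\mu|\le2W_k\}$. By our assumption,
\begin{equation}\label{HS}
|E_j||F_k|\le C\frac{n_\Lambda(2T_j)\,n_M(2W_k)}{(W_jT_k)^d}\to0
\end{equation}
when $T_j\to\infty$ and $j-k$ is fixed.

Let $\K=\Pi_\Lambda\Pi_M$ and $\|f\|_{(s)}\le1$, so that $\K f=\sum_jw_j$ with $w_j=\sum_k\chi_j\Delta_jv_k$. On the one hand, $\|\Delta_jv_k\|_2\le2\tau_{j-1}(v_k)$. On the other hand,
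\[
\|\Delta_jv_k\|_\infty\le C\|v_k\|_\infty\le C|F_k|^{1/2}\|v_k\|_2.
\]
Therefore
\[
2^{js}\|w_j\|_2\le C\sum_k\min\Big(2^{-|j-k|},\,2^{(j-k)s}|E_j|^{1/2}|F_k|^{1/2}\Big).
\]
By \eqref{HS} this tends to zero as $T_j\to\infty$, uniformly in $f$ and $R_0$. Applying \eqref{piece} to $\Pi_Mf$, we conclude that
\begin{equation}\label{compact}
2^{ls}\tau_l(\K f)\le C\sum_j\min\Big(2^{-|l-j|},\,2^{(l-j)s}\,2^{js}\|w_j\|_2\Big)\to0
\end{equation}
as $2^lR_0\to\infty$, again uniformly.

By \eqref{compact} we can fix $R_0$ so that the norm of $\K$ on $\B_1$ is less than $1$. Next, the unit ball of $\B_s$ is precompact in $L^2$ by the Kolmogorov--Riesz criterion. Together with \eqref{compact} this shows that $\K$ is compact on every $\B_s$. The operator $I-\K$ is injective on $\B_s\subset\B_1$, so by the Fredholm alternative it is bijective on every $\B_s$, and hence on $\Sw$.

Now let $u\in\Sw$ solve $u-\K u=\Pi_\Lambda g_1-\K g_2$ and put $v=\Pi_M(g_2-u)$. Then $u=\Pi_\Lambda(g_1-v)$, and $f=u+v$ is the required function. To see that $(\Lambda,M)$ is not a uniqueness pair, add a new point $x_0$ to $\Lambda$, take $g_2=0$, and take $g_1$ which equals $1$ at $x_0$ and vanishes near the old points.

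We turn to part (ii). Let $(x^{(j)},\xi^{(j)})$ be a dense sequence in $\R^{2d}$ and put
\[
\Lambda=\bigcup_j\{\lambda\in x^{(j)}+\Z^d:|\lambda|\ge R_j\},\qquad M=\bigcup_j\{\mu\in\xi^{(j)}+\Z^d:|\mu|\ge R_j\},
\]
where $R_j\ge j$ is so large that $\omega(R)\ge j$ for $R\ge R_j$. The counting functions are then $O(R^d\omega(R))$. Let $f$ and $\hat f$ vanish to infinite order on these sets. By the Poisson formula, the Zak transform of $f$ can be written in two ways:
\[
Z(x,\xi)=\sum_{n\in\Z^d}f(x+n)e(-n\cdot\xi)=\sum_{m\in\Z^d}\hat f(\xi+m)e\big((\xi+m)\cdot x\big).
\]
The terms of the two sums are eigenfunctions of
\[
U=-\frac1{2\pi i}\frac{\partial}{\partial\xi_1}\qquad\text{and}\qquad V=\frac1{2\pi i}\frac\partial{\partial x_1}-\xi_1
\]
respectively, and only finitely many of them have a nonzero Taylor series at $(x^{(j)},\xi^{(j)})$. So the formal Taylor series of $Z$ at this point is a finite sum $\sum_kZ_k$ with $UZ_k=kZ_k$, and it is annihilated by $Q(V)$ for some nonzero polynomial $Q$. Since $UV-VU=(2\pi i)^{-1}$, we have
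\[
(U-k)^lQ(V)Z_k=(2\pi i)^{-l}Q^{(l)}(V)Z_k,\qquad l\ge0.
\]
Thus the series $Q(V)Z_k$ lie in different generalized eigenspaces of $U$. Their sum is zero, so each of them is zero, and the choice $l=\deg Q$ gives $Z_k=0$. Hence $Z$ vanishes on a dense set and $f=0$. \qed

\section{Proof of Theorem \ref{half}}

Let $\Lambda$ be $\alpha$-separated and $n_M(R)=O(R^q)$. We may assume that both sets are nonempty. If $q<d$, then Theorem \ref{flat} applies with a large $A$, because $n_\Lambda$ grows polynomially. If $q<1+1/\alpha$, choose $r'$ with $\max(1,q)<r'<1+1/\alpha$, so that $r-1>\alpha$. Then $M$ satisfies (a) with the exponent $r'$ and any $\eps$. The numbers $n_\Lambda(x,|x|^{-\alpha})$ are bounded for $|x|\ge1$, so $\Lambda$ satisfies (b) with $\kappa=1$, $\sigma=-\alpha$ and any $\eps$, and Theorem \ref{sparse} applies. In both cases $(\Lambda,M)$ is not a uniqueness pair.

Now let $q=\max(d,1+1/\alpha)$. Take a sequence $\eta_j$ in which every element of $\Q^{d-1}$ occurs infinitely often, and consider the blocks with the parameters
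\[
T_j=\lceil W_j^{1/\alpha}\rceil,\qquad W_j,\qquad h=1/W_j,\qquad v=0,\qquad\eta_j,
\]
where $W_1<W_2<\dots$ are powers of $2$. From the $j$th block we keep only finite sets $\Lambda_j$ and $M_j$. We make them so large that the sum of $\br x^{-d-1}$ over the discarded points $x$, multiplied by the constant of Lemma \ref{block}, is less than $1/j$. After that we choose $W_{j+1}>|M_1|+\dots+|M_j|$. Put $\Lambda=\bigcup\Lambda_j$ and $M=\bigcup M_j$.

If $\lambda\in\Lambda_j$ and $\lambda'\in\Lambda_k$ are distinct and $k\le j$, then both lie in $W_j^{-1}\Z^d$, and
\[
|\lambda-\lambda'|\ge W_j^{-1}\ge T_j^{-\alpha}\ge\max(|\lambda|,|\lambda'|)^{-\alpha}.
\]
So $\Lambda$ is $\alpha$-separated. The set $M_j$ is contained in $2T_jW_j+1\le CW_j^q$ translates of $W_j\Z^d$. Therefore, for $W_j/4\le R<W_{j+1}/4$,
\[
n_M(R)\le W_j+CW_j^q(R/W_j)^d\le CR^q.
\]

Finally, if $f|_\Lambda=0$ and $\hat f|_M=0$, then Lemma \ref{block} and \eqref{poisson} give
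\[
\Big|\sum_{m\in W_j\Z^d}\hat f\big((\tau,\eta_j)+m\big)\Big|\le\frac{C_f}j,\qquad\tau\in\R.
\]
Passing to the limit along those $j$ for which $\eta_j=\eta$, we get $\hat f(\tau,\eta)=0$ for all rational $\eta$. Hence $f=0$. \qed

\section{Proof of Theorem \ref{line}}

The second assertion is a special case of Theorem \ref{sparse}. For the first one we use blocks which have too few points to make the periodization of $f$ vanish. We place these points in one half of the period, which forces the periodization to be exponentially small near the origin.

Let $0<\eps<2^{-p-2}$ be a rational number to be chosen later, and let $n\in\N$ be such that $\eps n\in\N$. Define $T$ by $2n=\frac4pT^p$, put $s_k=(k/2n)^{1/p}$ for $2\eps n<k\le2n$, and let
\[
\Lambda_n=\bigcup_k(Ts_k+2T\Z),\qquad M_n=\Big\{\frac m{2T}:m\in\Z,\ |m|>n\Big\}.
\]
By Young's inequality,
\begin{equation}\label{countM}
n_{M_n}(R)\le(4TR-2n)_+\le\tfrac4qR^q.
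\end{equation}
Put $\theta_0=1-2^{-p-1}\eps$. For $r<1$ we have $n_{\Lambda_n}(Tr)\le2n(r^p-\eps)_+\le2n\theta_0r^p$. For $1\le r\le2$ we have $r^p+(2-r)^p\ge2$ by convexity, so
\[
n_{\Lambda_n}(Tr)\le2n(1-\eps)+2n\big(1-(2-r)^p\big)+1\le2n(r^p-\eps/2)\le2n\theta_0r^p.
\]
Increasing $r$ by $2$ adds $4n(1-\eps)$ points and increases $r^p$ by at least $2$. Hence for all $R>0$
\begin{equation}\label{countL}
n_{\Lambda_n}(R)\le\tfrac{4\theta_0}pR^p.
\end{equation}

We claim that if $\eps$ is small, and if $f|_{\Lambda_n}=0$ and $\hat f|_{M_n}=0$ for infinitely many $n$, then $f=0$. For such $n$ the function
\[
F(t)=\sum_{j\in\Z}f(Tt+2Tj)=\frac1{2T}\sum_{|m|\le n}\hat f\Big(\frac m{2T}\Big)e^{\pi imt}
\]
vanishes at all the points $s_k$. Therefore
\[
|F(t)|=P(t)\,|Q(e^{\pi it})|,\qquad P(t)=\prod_k\Big|\sin\frac{\pi(s_k-t)}2\Big|,
\]
where $Q$ is a polynomial of degree at most $2\eps n$.

Let $t=-2\beta/\pi$ with $0<\beta<\pi/2$. All the $s_k$ lie in $(0,1]$, and at least $2^{-p}n$ of them lie in $(0,1/2]$. Thus
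\[
\frac{P(t)}{P(0)}=\prod_k\cos\beta\,\Big(1+\tan\beta\cot\frac{\pi s_k}2\Big)\ge\Big(\cos^2\beta\,(1+\tan\beta)^{2^{-p}}\Big)^n.
\]
The base on the right exceeds $1$ for small $\beta$. So there are an interval $I\subset(-1,0)$ and $c>0$, depending only on $p$, such that $P(t)\ge e^{cn}P(0)$ on $I$. Lagrange interpolation at equally spaced points of an arc gives
\[
\max_{|z|=1}|Q(z)|\le C_I^{2\eps n}\sup_{t\in I}|Q(e^{\pi it})|\le C_I^{2\eps n}e^{-cn}\frac{\|F\|_\infty}{P(0)},
\]
where $C_I>1$ depends only on $I$. We fix $\eps$ so that $C_I^{2\eps}\le e^{c/2}$.

Let $x\in\R$ be fixed and $n\to\infty$. Since $s_k\ge\eps^{1/p}$, we have
\[
P(x/T)\le(1+C_\eps|x|/T)^{2n}P(0)=e^{o(n)}P(0).
\]
Hence $|F(x/T)|\le e^{-cn/2+o(n)}\|F\|_\infty$. But $\|F\|_\infty$ stays bounded and $F(x/T)\to f(x)$, which proves the claim.

It remains to combine the blocks. The functions $n_{\Lambda_n}(R)/R^p$ and $n_{M_n}(R)/R^q$ tend to zero as $R\to\infty$, and they vanish on an interval $(0,r_n)$, where $r_n\to\infty$. Fix $\delta>0$. By \eqref{countM} and \eqref{countL}, the unions $\Lambda$ and $M$ over a sufficiently fast growing sequence of $n$ satisfy
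\[
n_\Lambda(R)\le\tfrac4p(\theta_0+\delta)R^p,\qquad n_M(R)\le\tfrac4q(1+\delta)R^q
\]
for all $R>0$. By the claim they form a uniqueness pair. Passing to $(t\Lambda,t^{-1}M)$ with a suitable $t$, we obtain \eqref{theta} with $\theta=(\theta_0+\delta)^{1/p}(1+\delta)^{1/q}$, which is less than $1$ for small $\delta$. \qed

\section{Concluding remarks}\label{remarks}

We end with three comments and a question.

\begin{enumerate}[(1)]
\item Here is the proof of \eqref{4WTd}, which follows the argument of \cite{Ku}. Assume that
\[
f(x)=\sum_{\lambda\in\Lambda}f(\lambda)a_\lambda(x)+\sum_{\mu\in M}\hat f(\mu)b_\mu(x)
\]
for all $f\in C_c^\infty(\R^d)$, where $n_M(R)$ and $b_\mu(x)$ are polynomially bounded in all variables. The lattice $\sqrt d\,R_1^{-1}\Z^d$ has at least $c(R_1R_2)^d$ points $\xi$ with $|\xi|\le R_2/2$. If \eqref{4WTd} fails, then some function
\[
f(x)=\phi(2x/R_1)\sum_\xi c_\xi e(\xi\cdot x),\qquad\sum_\xi|c_\xi|^2=1,
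\]
vanishes on $\Lambda$ and has $\hat f(\mu)=0$ for $\mu\in M$, $|\mu|\le R_2$. The first factor equals $1$ on a period cell of the second, so $|f(x)|\ge1$ for some $|x|\le R_1$. For $|\mu|>R_2$ and every $N$ we have $|\hat f(\mu)|\le C_N(R_1R_2)^{2d}(R_1|\mu|)^{-N}$. The formula then gives $|f(x)|\le C/(R_1R_2)$, a contradiction for large $R_1R_2$.

\item The pairs constructed in Theorems \ref{main}, \ref{half} and \ref{line} remain uniqueness pairs after any finite number of nodes is removed, because the proofs use only the blocks of large index.

\item We have not tried to optimize $\theta$ in Theorem \ref{line}. It would be interesting to find its infimum, already for $p=q=2$.
\end{enumerate}

The main question that we leave open is whether $n_\Lambda(R)+n_M(R)=o(R^{d+1})$ rules out uniqueness for $d\ge2$ without any local assumption. We expect that it does. A proof cannot produce zeros of infinite order, by Theorem \ref{flat}(ii). Nor can it prescribe arbitrary values at the distant nodes. Indeed, for every $R>0$ and $f\in\Sw(\R^2)$ the Poisson formula gives
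\[
\sum_{k,l\in\Z}(-1)^lf\Big(\big(k+\tfrac12\big)R,\frac lR\Big)=\sum_{k,l\in\Z}(-1)^k\hat f\Big(\frac kR,\big(l+\tfrac12\big)R\Big),
\]
and both sets of nodes have density $1$ and avoid the disc $|x|<R/2$. So as soon as the density is allowed to tend to infinity, the samples may satisfy infinitely many independent linear relations, and the corrections would have to respect all of them.

\begin{thebibliography}{99}

\bibitem{Ad} A. Adve, \emph{Density criteria for Fourier uniqueness phenomena in $\R^d$}, arXiv:2306.07475.

\bibitem{AB} W. O. Amrein and A. M. Berthier, \emph{On support properties of $L^p$-functions and their Fourier transforms}, J. Funct. Anal., 24 (1977), pp. 258--267.

\bibitem{ALS} G. Ascensi, Yu. Lyubarskii, and K. Seip, \emph{Phase space distribution of Gabor expansions}, Appl. Comput. Harmon. Anal., 26 (2009), pp. 277--282.

\bibitem{Be} M. Benedicks, \emph{On Fourier transforms of functions supported on sets of finite Lebesgue measure}, J. Math. Anal. Appl., 106 (1985), pp. 180--183.

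\bibitem{Bo} E. Bombieri, \emph{Algebraic values of meromorphic maps}, Invent. Math., 10 (1970), pp. 267--287.

\bibitem{Ho} L. H\"ormander, \emph{An Introduction to Complex Analysis in Several Variables}, 3rd ed., North-Holland, 1990.

\bibitem{Ko} M. N. Kolountzakis, \emph{Fourier pairs of discrete support with little structure}, J. Fourier Anal. Appl., 22 (2016), pp. 1--5.

\bibitem{Ku} A. Kulikov, \emph{Fourier interpolation and time-frequency localization}, J. Fourier Anal. Appl., 27 (2021), Paper No. 58.

\bibitem{KNS} A. Kulikov, F. Nazarov, and M. Sodin, \emph{Fourier uniqueness and non-uniqueness pairs}, J. Math. Phys. Anal. Geom., 21 (2025), pp. 84--130.

\bibitem{Ly} T. K. Lysen, \emph{Critical and asymmetric Fourier uniqueness pairs}, arXiv:2509.17600.

\bibitem{OU} A. Olevskii and A. Ulanovskii, \emph{Discrete uniqueness sets for functions with spectral gaps}, Sb. Math., 208 (2017), pp. 863--877.

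\bibitem{RV} D. Radchenko and M. Viazovska, \emph{Fourier interpolation on the real line}, Publ. Math. Inst. Hautes \'Etudes Sci., 129 (2019), pp. 51--81.

\bibitem{RS} J. P. G. Ramos and M. Sousa, \emph{Fourier uniqueness pairs of powers of integers}, J. Eur. Math. Soc., 24 (2022), pp. 4327--4351.

\bibitem{SVW} C. Shubin, R. Vakilian, and T. Wolff, \emph{Some harmonic analysis questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal., 8 (1998), pp. 932--964.

\bibitem{Sl} D. Slepian, \emph{On bandwidth}, Proc. IEEE, 64 (1976), pp. 292--300.

\end{thebibliography}

\end{document}
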